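# The Holmes space and the classification of Lipschitz-free spaces over the classical Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Urysohn metric space $\mathbb U$ spans a unique Banach space, the Holmes space $\mathcal F(\mathbb U)$. We show that this space is isomorphic to $\mathcal F(c_0)$ and has a Schauder basis, and we determine its reflexive complemented subspaces. It is not isomorphic to Pełczyński's universal space, whereas $\mathcal F(L_1)$ is. The same methods show that for $X,Y$ among $c_0$, $\ell_p$, $L_p$ ($1\le p<\infty$), the free spaces $\mathcal F(X)$ and $\mathcal F(Y)$ are isomorphic only if $X$ and $Y$ are.

## 1. Introduction

All Banach spaces are real. We write $X\simeq Y$ for linear isomorphism, and $X\subset_c Y$ if $X$ is isomorphic to a complemented subspace of $Y$. For a pointed metric space $M$, the Lipschitz-free (Kantorovich–Rubinstein) space $\mathcal F(M)$ is the closed span of the evaluations $\delta_x$ in $\mathrm{Lip}_0(M)^*$.

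Holmes [Ho] proved that every isometric copy of $\mathbb U$ through the origin of a Banach space spans the same space, $\mathbb H=\mathcal F(\mathbb U)$. Melleray, Petrov and Vershik [MPV] explained this by their criterion of linear rigidity. They named the description of $\mathbb H$ as their most important concrete question, and recorded that it is unknown whether $\mathbb H$ has a basis. Identifying $\mathbb H$ is a case of a basic problem of the subject: deciding when two free spaces are isomorphic.

### Previous results

Let $\mathbb P$ be Pełczyński's universal space [Pe]. It has a basis, and $X\subset_c\mathbb P$ for every separable $X$ with the bounded approximation property (BAP).

* Fonf and Wojtaszczyk [FW] proved that $\mathbb H$ has the metric approximation property (MAP), so $\mathbb H\subset_c\mathbb P$. Hájek and Pernecká [HP] found bases in $\mathcal F(\mathbb R^n)$ and $\mathcal F(\ell_1)$.
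* Godefroy and Kalton [GK] proved $\mathcal F(\mathbb P)\simeq\mathbb P$. Dutrieux and Ferenczi [DF] proved $\mathcal F(C(K))\simeq\mathcal F(c_0)$ for infinite compact metric $K$.
* Free spaces over superreflexive spaces are weakly sequentially complete [KP, ANPP]. Hence $\mathcal F(\ell_p)$ and $\mathcal F(L_p)$, $1<p<\infty$, differ from $\mathcal F(c_0)$. Smith [Sm] comments on the scarcity of such invariants as of June 2026.
* Mason [Ma] proved that $\mathcal F(\mathbb R^n)$ has the Dunford–Pettis property.
* Cúth and Kalenda [CuK] proved that, for separable $X$, the space $\mathcal F(X)$ is complemented in its bidual exactly when $X$ is isomorphic to a Hilbert space. This separates $\mathcal F(\ell_2)$ from the others. (My comparison with that recent preprint is limited to its main theorem.)

### New results

**Theorem A.**
1. $\mathbb H\simeq\mathcal F(c_0)$.
2. $\mathbb H$ has a Schauder basis.
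3. A reflexive space $X$ satisfies $X\subset_c\mathbb H$ if and only if $X$ has the approximation property and $X^*$ embeds isomorphically in $L_1[0,1]$. In particular, $\mathbb H\not\simeq\mathbb P$.

**Theorem B.** $\mathcal F(L_1)\simeq\mathbb P$. Thus every separable space with the BAP, for example $c_0$, is isomorphic to a complemented subspace of $\mathcal F(L_1)$.

**Theorem C.**
1. $\mathcal F(\ell_1)$ has the Dunford–Pettis property.
2. Let $X,Y$ be reflexive, let $Y$ have a basis, and suppose $X\subset_c\mathcal F(Y)$. Then, for some probability measure $\rho$, a finite-codimensional subspace of $X^*$ embeds in $L_s(\rho;Y^*)$ for every $1\le s<\infty$.
3. For $1<p,q<\infty$, we have $\ell_q\subset_c\mathcal F(\ell_p)$ only if $q=p$.

**Theorem D (classification).** Let $X,Y$ be among $c_0$, $\ell_p$, $L_p$ ($1\le p<\infty$). Then $\mathcal F(X)\simeq\mathcal F(Y)$ if and only if $X\simeq Y$.

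The invariant behind Theorem D is $\Sigma(M)=\{q\in(1,\infty):\ell_q\subset_c\mathcal F(M)\}$.

| $M$ | $\Sigma(M)$ |
|---|---|
| $\ell_1$ | $\emptyset$ |
| $\ell_p$, $1<p<\infty$ | $\{p\}$ |
| $L_p$, $1<p<\infty$ | a set with minimum $\min(2,p)$ and maximum $\max(2,p)$ |
| $c_0$ or $\mathbb U$ | $[2,\infty)$ |
| $L_1$ | $(1,\infty)$ |

These results are isomorphic; we do not give an isometric axiomatization of $\mathbb H$.

### Results used

Every Lipschitz map $f:M\to X$ into a Banach space has a linearization $\delta_x\mapsto f(x)-f(0)$, of norm $\mathrm{Lip}(f)$. We write $\langle\mu,g\rangle$ for $\langle\mu,g-g(0)\rangle$. If $0\in N\subset M$, then $\mathcal F(N)\subset\mathcal F(M)$ isometrically, and this subspace is complemented when $N$ is a Lipschitz retract. Besides textbook facts, we use the following.

* **(F1)** [GK] If $X$ is separable, the linearization $\beta:\mathcal F(X)\to X$ of the identity has a linear isometric right inverse. If $X$ has the MAP, so does $\mathcal F(X)$.
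* **(F2)** [Ka] $\mathcal F(X)\simeq\ell_1(\mathcal F(X))$ for every Banach space $X$. By Pełczyński's decomposition method, $Y\subset_c\mathcal F(X)\subset_c Y$ therefore implies $Y\simeq\mathcal F(X)$.
* **(F3)** Every separable metric space embeds bi-Lipschitzly in $c_0$ [Ah]. The space $c_0$ is a Lipschitz retract of every metric space containing it [Li].
* **(F4)** [CaK] A separable space with the MAP admits finite-rank operators $R_n\to I$ strongly with $R_nR_m=R_{\min(n,m)}$ for $n\ne m$.
* **(F5)** [Pe, JRZ] For every finite-dimensional $D$ there is a finite-dimensional $D'$ such that $D\oplus_1D'$ has a basis with constant at most a universal constant.
* **(F6)** [ANPP, Theorem 2.3] Let $M$ be complete, $W\subset\mathcal F(M)$ relatively weakly compact and $\varepsilon>0$. There are a compact $K\subset M$ and a map $T:W\to\mathcal F(K)$ with $\|\mu-T\mu\|\le\varepsilon$ on $W$, such that $T$ is a uniform limit on $W$ of bounded operators. In particular $T(W)$ is relatively weakly compact.

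## 2. Proof of Theorem A(1)

We use one property of $\mathbb U$: *finitely many closed balls $B(c_i,r_i)$ with $d(c_i,c_j)\le r_i+r_j$ have a common point.* Indeed, $h(c)=\min_i(r_i+d(c_i,c))$ satisfies $|h(c)-h(c')|\le d(c,c')\le h(c)+h(c')$. By Urysohn's extension property, some $z$ has $d(z,c_i)=h(c_i)\le r_i$ for all $i$.

**Proposition 2.1.** $\mathbb U$ is a $16$-Lipschitz retract of every metric space $M\supset\mathbb U$.

*Proof.* Let $(u_n)$ be dense in $\mathbb U$. For $x\in M$ put $\Delta(x)=d(x,\mathbb U)$ and $D_n(x)=\min_{k<n}d(x,u_k)$, with $D_1=\infty$. Define
$$a_n(x)=d(x,u_n)+5\big(2\Delta(x)-D_n(x)\big)_+,\qquad f_x(u)=\inf_n\big(a_n(x)+d(u_n,u)\big)\quad(u\in\mathbb U).$$
Each $a_n$ is $16$-Lipschitz. So $\sigma(x,y)=\sup_u|f_x(u)-f_y(u)|$ is a pseudometric on $M$ with $\sigma\le16d$.

Each $f_x$ is $1$-Lipschitz and $f_x\ge d(x,\cdot)$, with equality for $x\in\mathbb U$. Hence $|f_x(v)-d(u,v)|\le f_x(u)$ for $u,v\in\mathbb U$, with equality at $v=u$. Thus $\sigma(x,u)=f_x(u)$ for $u\in\mathbb U$. In particular $\sigma=d$ on $\mathbb U$.

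Let $x\notin\mathbb U$, so $\Delta=\Delta(x)>0$. Let $m$ be the first index with $d(x,u_m)<2\Delta$. Then $a_m(x)=d(x,u_m)<2\Delta$. For large $n$ we have $D_n(x)\le6\Delta/5$, and so
$$a_n(x)\ge d(x,u_n)+4\Delta\ge a_m(x)+d(u_m,u_n).$$
Therefore finitely many indices suffice in the infimum defining $f_x$. Approximating the corresponding $a_n(x)$ by rationals shows that $(M,\sigma)$ is separable. It also follows that there is a finite set $S_x\subset\mathbb U$ with
$$f_x(u)=\min_{s\in S_x}\big(f_x(s)+d(s,u)\big)\qquad(u\in\mathbb U).\tag{1}$$
For $x\in\mathbb U$, (1) holds with $S_x=\{x\}$.

Let $(x_k)$ be $\sigma$-dense. We extend the identity of $\mathbb U$, one point at a time, to a $\sigma$-nonexpansive map $r$ into $\mathbb U$. Choose $r(x_k)$ in all the balls $B(s,\sigma(x_k,s))$, $s\in S_{x_k}$, and $B(r(x_j),\sigma(x_k,x_j))$, $j<k$. This is possible by the intersection property and the inductive hypothesis. By (1), $d(r(x_k),u)\le\sigma(x_k,u)$ for every $u\in\mathbb U$, so the induction continues. By completeness, $r$ extends to a $\sigma$-nonexpansive map on $M$. ∎

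Regard $\mathbb U$ as a subset of $\ell_\infty$. Extending coordinatewise and retracting, we see that every Lipschitz map into $\mathbb U$ extends to any larger domain. Hence a bi-Lipschitz copy of $\mathbb U$ in $c_0$ is a Lipschitz retract of $c_0$. Also $\mathbb U$ contains $c_0$ isometrically. By (F3), $\mathbb H\subset_c\mathcal F(c_0)\subset_c\mathbb H$, and (F2) gives Theorem A(1).

## 3. Proof of Theorem A(2)

The key fact is that all finite-dimensional spaces are uniformly complemented in $\mathbb H$. We replace each point by the uniform measure on its fibre in a covering graph of large girth. Khot and Naor [KN] used uniform measures on cosets in a related way.

**Proposition 3.1.** For each finite-dimensional normed space $E$ there are operators $u:E\to\mathbb H$ and $v:\mathbb H\to E$ with $vu=I$, $\|u\|\le2$ and $\|v\|\le3$.

*Proof.* Perturbing the lifting in (F1), we get a finite set $0\in A\subset E$ and $T:E\to\mathcal F(A)$ with $\beta T=I$ and $\|T\|\le2$. Let $R=\max_{a\in A}\|a\|$. Let $G$ be the complete graph on $A$, with the edge $ab$ realized as an interval of length $\|a-b\|$. The map $j:G\to E$ that fixes $A$ and is affine on edges is $1$-Lipschitz and bounded by $R$.

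The group $\pi_1(G)$ is free, hence residually finite. Only finitely many nontrivial conjugacy classes contain a loop of length at most $100R$. A normal subgroup of finite index that avoids them gives a finite connected cover $\pi:\Gamma\to G$ with no cycle of length at most $100R$. In the path metric, every ball of radius $10R$ in $\Gamma$ is isometric to a metric tree. Regard $\Gamma$ as a subset of $\mathbb U$.

Let $m_a\in\mathbb H$ be the average of $\delta_p$ over $p\in\pi^{-1}(a)$. The lifts of the edge $ab$ match the two fibres, so $\|m_a-m_b\|\le\|a-b\|$. Thus $S\delta_a=m_a-m_0$ defines a contraction $S:\mathcal F(A)\to\mathbb H$. Put $u=ST$. It suffices to extend $\varphi=j\pi:\Gamma\to E$ to a $3$-Lipschitz map on $\mathbb U$, because its linearization $v$ then satisfies $vS=\beta$.

Let $z\in\mathbb U$ have $t=d(z,\Gamma)\le R$, and let $p_z\in\Gamma$ be a nearest point. Put
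$$\psi_z(p)=\max_{w\in\Gamma}\big(d(p,w)-2d(z,w)\big)\qquad(p\in\Gamma).$$
Then $\psi_z(p_z)\le0$ and $\psi_z(p)\ge d(p,p_z)-2t$, so all minimizers of $\psi_z$ lie in $B(p_z,2t)$. Moreover
$$d(p,w)-2d(z,w)\le d(p,p_z)-d(p_z,w)+2t,$$
so the maximum may be restricted to $w\in B(p_z,4t)$.

Call a function $c+d(\cdot,w)$ a cone. In a compact tree, the maximum of two cones is a cone whose vertex lies on the segment joining their vertices. A uniform limit of cones is also a cone. Hence $\psi_z$ has a unique minimizer $r(z)$, and
$$\psi_z=\min\psi_z+d(\cdot,r(z))\quad\text{on }B(p_z,10R).$$
Clearly $r(z)=z$ for $z\in\Gamma$. If also $d(z',\Gamma)\le R$ and $d(z,z')\le R$, then $r(z')\in B(p_z,5R)$ and $r(z)\in B(p_{z'},5R)$. Therefore
$$2d(r(z),r(z'))=\psi_z(r(z'))-\psi_z(r(z))+\psi_{z'}(r(z))-\psi_{z'}(r(z'))\le4d(z,z').$$
Since $\|\varphi\|\le R$, the map $\varphi r$ is $2$-Lipschitz on the whole $R$-neighbourhood of $\Gamma$. The required extension is $(1-d(z,\Gamma)/R)_+\,\varphi(r(z))$, taken to be zero outside that neighbourhood. ∎

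Put $X=\mathcal F(c_0)\simeq\mathbb H$. Let $V$ be any $\ell_1$-sum of a sequence of finite-dimensional spaces. Proposition 3.1 and (F2) give $\ell_1(V)\subset_cX$. Consequently
$$X\oplus V\simeq X.\tag{2}$$

The rest follows classical constructions of Johnson, Rosenthal and Zippin [Jo, JRZ]. By (F1), $X$ has operators $R_n$ as in (F4). Let $E_n=(R_n-R_n^2)X$ and $\widetilde X=X\oplus_1(\bigoplus E_n)_{\ell_1}$. Define finite-rank operators on $\widetilde X$ by
$$P_n(x;e_1,e_2,\dots)=(w;\,e_1,\dots,e_{n-1},\,w-R_nw,\,0,\dots),\qquad w=R_nx+e_n.$$
Then $P_n^2=P_n$. For $m<n$, the operator $R_m$ vanishes on $E_n$ and $R_n$ is the identity on $R_mX$. This gives $P_mP_n=P_nP_m=P_m$. Also $P_n\to I$ strongly.

Thus the spaces $D_n=(P_n-P_{n-1})\widetilde X$, with $P_0=0$, form a finite-dimensional decomposition of $\widetilde X$. Take $D_n'$ as in (F5). The space $\widetilde X\oplus_1(\bigoplus D_n')_{\ell_1}$ has the decomposition $(D_n\oplus_1D_n')$, whose terms have bases with uniformly bounded constants. Their concatenation is a basis. By two applications of (2), this space is isomorphic to $X$. This proves Theorem A(2).

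## 4. Constructing complemented subspaces

Suppose each $\xi\in X$ is encoded by a probability measure on a Banach space $Z$. We show that it is enough to decode $\xi$ locally and modulo lattices. A map is *locally $L$-Lipschitz* if it is $L$-Lipschitz on some neighbourhood of each point.

**Proposition 4.1.** Let $(x_i)_{i\ge1}$ be linearly independent with dense span in $X$. Let $R_n$ be uniformly bounded operators on $X$ such that, for each $i$, $R_nx_i=x_i$ for all large $n$. Let $K\subset Z$ be compact and let $(\nu_\xi)_{\xi\in X}$ be probability measures on $K$. Suppose there are constants $C,L$ such that:

* **(a)** $\left|\int g\,d\nu_\xi-\int g\,d\nu_{\xi'}\right|\le C\,\mathrm{Lip}(g)\|\xi-\xi'\|$ for all Lipschitz $g$ and all $\xi,\xi'$.
* **(b)** For each $n\ge1$ there are a discrete subgroup $\Lambda_n\subset X$, an open set $V_n\supset K$ and a locally $L$-Lipschitz map $\psi_n:V_n\to X/\Lambda_n$ such that, for every $\xi$, $\psi_n=R_n\xi+\Lambda_n$ holds $\nu_\xi$-almost everywhere.

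Then $X\subset_c\mathcal F(Z)$.

*Proof.* **Step 1: gluing.** Starting from $F_0=0$, we construct maps $F_n:Z\to X$ and numbers $\varepsilon_n>0$ with $\mathrm{Lip}(F_n)\le L+1-2^{-n}$ and $\|F_n-F_{n-1}\|_\infty\le2^{-n}$, such that
$$z\in K,\quad\psi_n(z)=x+\Lambda_n,\quad\|x-F_{n-1}(z)\|\le\varepsilon_n\quad\Longrightarrow\quad F_n(z)=x.\tag{3}$$

Choose a Lipschitz $\chi:Z\to[0,1]$ equal to $1$ on $K$, with closed support in $V_n$. Choose $\gamma>0$ and $0<\tau\le2^{-n}$ so that nonzero elements of $\Lambda_n$ have norm greater than $3\tau$ and
$$\gamma(2L+1)+\tau\,\mathrm{Lip}(\chi)\le2^{-n}.$$
Let $\lambda(t)=\min\{1,\gamma(\log(\tau/t))_+\}$, with $\lambda(0)=1$, and put $\varepsilon_n=\tau e^{-1/\gamma}$. Define $\theta:X/\Lambda_n\to X$ by $\theta(w+\Lambda_n)=\lambda(\|w\|)w$ for $\|w\|\le\tau$, and $\theta=0$ elsewhere. The same formula then holds for $\|w\|<2\tau$. Set
$$F_n=F_{n-1}+\chi\cdot\theta(\psi_n-F_{n-1}),$$
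with the last term zero outside $V_n$. Property (3) and the uniform estimate are immediate.

Since $Z$ is convex, it suffices to check the Lipschitz bound locally. Near any point, either the last term vanishes, or $\psi_n$ has an $L$-Lipschitz lift $\tilde\psi$ to $X$ such that $w=\tilde\psi-F_{n-1}$ has norm less than $2\tau$. In the second case take nearby $z,z'$ with $\|w(z')\|\le\|w(z)\|$. The inequality $a\log(b/a)\le b-a$ gives
$$\big|\lambda(\|w(z)\|)-\lambda(\|w(z')\|)\big|\,\|w(z')\|\le\gamma\|w(z)-w(z')\|.$$
So, with $t=\chi(z)\lambda(\|w(z)\|)\in[0,1]$,
$$F_n(z)-F_n(z')=(1-t)\big(F_{n-1}(z)-F_{n-1}(z')\big)+t\big(\tilde\psi(z)-\tilde\psi(z')\big)+e,$$
where $\|e\|\le(\gamma(2L+1)+\tau\,\mathrm{Lip}(\chi))\|z-z'\|$. This proves the bound. The limit $F=\lim F_n$ is $(L+1)$-Lipschitz. Let $v$ be its linearization.

**Step 2: a small cube.** Put $R_0=0$. Choose $t_i>0$ with $t_i\|x_i\|\le2^{-i}$ and
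$$t_i\|(R_n-R_{n-1})x_i\|\le2^{-i}\varepsilon_n\quad\text{for all }n.$$
For each $i$, only finitely many of these conditions are nontrivial. Let $\mathcal Q=\{\sum s_it_ix_i:0\le s_i\le1\}$. For $\xi\in\mathcal Q$ we have $\|R_n\xi-R_{n-1}\xi\|\le\varepsilon_n$. By (3) and induction, $F_n=R_n\xi$ holds $\nu_\xi$-a.e. Hence $F=\xi$ holds $\nu_\xi$-a.e.

The map $m(\xi)=\int\delta_z\,d\nu_\xi(z)\in\mathcal F(Z)$ is $C$-Lipschitz by (a), and $v\,m(\xi)=\xi-F(0)$ for $\xi\in\mathcal Q$.

**Step 3: averaging**, as in [GK, GO]. Let $\xi=\sum s_jt_jx_j$ with $s_j$ independent and uniform on $[0,1]$. Let $\xi^{(i)}$ be the same sum without its $i$-th term. Define $u$ on $\mathrm{span}(x_i)$ by
$$ux_i=t_i^{-1}\,\mathbb E\big[m(\xi^{(i)}+t_ix_i)-m(\xi^{(i)})\big].$$
Then $vux_i=x_i$. If $g$ is $1$-Lipschitz, then $h=\langle m(\cdot),g\rangle$ is $C$-Lipschitz. By the theorems of Rademacher and Fubini, $h$ is almost surely differentiable at $\xi$ along $\mathrm{span}(x_1,\dots,x_N)$, and $\langle ux_i,g\rangle=\mathbb E\,\partial_{x_i}h(\xi)$. Thus $|\langle ux,g\rangle|=|\mathbb E\,\partial_xh(\xi)|\le C\|x\|$ on the span. So $u$ extends to a bounded right inverse of $v$. ∎

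### 4.1. The "if" part of Theorem A(3)

We may assume that $X$ is infinite-dimensional. It is separable, and it has the MAP by Grothendieck's theorem on reflexive spaces. Choose $(x_i)$ as in Proposition 4.1. A standard perturbation gives uniformly bounded finite-rank operators $R_n$ fixing $x_1,\dots,x_n$. Put $X_n=R_nX$.

Since $X^*$ embeds in $L_1$, there is an operator $Q:L_\infty\to X$ with $Q(B_{L_\infty})\supset B_X$. Simple functions are dense in $L_\infty$ and $X_n$ is finite-dimensional. So some subspace $Y_n=\ell_\infty^{N_n}$ of $L_\infty$ satisfies $R_nQ(2B_{Y_n})\supset R_nB_X$. Perturb $R_nQ|_{Y_n}$ to an operator $Q_n:Y_n\to X_n$ with rational matrix, relative to some basis of $X_n$, so that
$$\sup_n\|Q_n\|<\infty,\qquad Q_n(3B_{Y_n})\supset R_nB_X.$$
Then $\Lambda_n=Q_n(2^{-n}\mathbb Z^{N_n})$ is discrete, and $Q_n$ maps the torus $G_n=Y_n/2^{-n}\mathbb Z^{N_n}$ onto $X_n/\Lambda_n$.

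In the compact group $G=\prod G_n$, the sets
$$\{y\in G:\ Q_ny_n=R_n\xi+\Lambda_n\text{ for all }n\}\qquad(\xi\in X)\tag{4}$$
are cosets of one closed subgroup. Let $\sigma_\xi$ be the Haar probability on the coset (4). Then $\sigma_\xi$ is the translate of $\sigma_{\xi'}$ by an element whose coordinates have representatives of norm at most $3\|\xi-\xi'\|$.

Let $Z$ be the space of complex null sequences, regarded as a real space isomorphic to $c_0$. With $r_n=2^{-n}/(2\pi)$, define a continuous map
$$\Theta:G\to Z,\qquad\Theta(y)=\big(r_ne^{iy_{n,j}/r_n}\big)_{n\ge1,\ j\le N_n}.$$
Let $K=\Theta(G)$ and $\nu_\xi=\Theta_*\sigma_\xi$. Then (a) holds with $C=3$. On $V_n=\{z:|z_{n,j}|>r_n/2\text{ for all }j\}$, the map $z\mapsto(r_n\arg z_{n,j})_j\in G_n$ is locally $2$-Lipschitz. Composing it with $Q_n$ gives (b). Hence $X\subset_c\mathcal F(c_0)\simeq\mathbb H$. ∎

### 4.2. Proof of Theorem B

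We need a tubular neighbourhood with control of the norm.

**Lemma 4.2.** Let $G$ be a torus, the quotient of a finite-dimensional normed space by a lattice. Let $\Theta:G\to Z$ be smooth and injective, and suppose each $D\Theta(y)$ has a left inverse of norm less than $L$. Then there is a locally $L$-Lipschitz map $r$ from a neighbourhood of $\Theta(G)$ to $G$ with $r\Theta=\mathrm{id}$.

*Proof.* If $A$ is such a left inverse at $y_0$, then $(A\,D\Theta(y))^{-1}A$ is one for $y$ near $y_0$. A partition of unity gives left inverses $A_y$ that depend smoothly on $y$, with $\|A_y\|<L$.

Put $\Psi(z,y)=(z,A_y(z-\Theta(y)))$. On the compact set $\{(\Theta(y),y):y\in G\}$, the map $\Psi$ is injective and the $y$-derivative of its second component is $-I$. So $\Psi$ is a diffeomorphism on a neighbourhood of this set. Let $r(z)$ be the second component of $\Psi^{-1}(z,0)$. Then $r\Theta=\mathrm{id}$ and $Dr(\Theta(y))=A_y$. Hence $\|Dr\|<L$ near $\Theta(G)$. ∎

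**Tori.** Renorm $X=\mathbb P$ so that it has a normalized monotone basis $(x_i)$. Let $R_n$ be the basis projections, $R_0=0$, and $X_n=R_nX$. Define finite sets
$$S_n=B_X\cap\Big\{\sum_{i\le n}t_ix_i:\ t_i\in2^{-i-1}\mathbb Z\Big\},\qquad S_0=\{0\}.$$
Then $R_nS_{n+1}\subset S_n$. Put $Y_n=\ell_1(S_n)$ and define contractions
$$Q_n:Y_n\to X_n,\quad e_s\mapsto s,\qquad\qquad B_n:Y_{n+1}\to Y_n,\quad e_s\mapsto e_{R_ns}.$$
They satisfy $Q_nB_n=R_nQ_{n+1}$.

Rounding coordinates shows that each point of $\frac34B_{X_n}$ is within $\frac14$ of $S_n$. Iterating gives $Q_n(2B_{Y_n})\supset B_{X_n}$. For $x\in X$, lift $R_Nx$ to $Y_N$, push it down by the maps $B_n$, and take a diagonal limit as $N\to\infty$. This gives $y_n\in Y_n$ with
$$B_ny_{n+1}=y_n,\qquad Q_ny_n=R_nx,\qquad\|y_n\|\le2\|x\|.\tag{5}$$

Let $G_n=Y_n/\mathbb Z^{S_n}$, let $G$ be the inverse limit of these tori under the $B_n$, and let $\Lambda_n=Q_n\mathbb Z^{S_n}$. The group $\Lambda_n$ is discrete. By (5), the cosets (4) are nonempty; let $\sigma_\xi$ be their Haar probabilities. Then $\sigma_\xi$ is the translate of $\sigma_{\xi'}$ by a sequence as in (5), with $x=\xi-\xi'$.

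**Corrugation.** The following construction is in the spirit of Nash [Na] and Cheeger–Kleiner [ChK]. Let $\Omega=\prod_{n\ge0}(\mathbb R/\mathbb Z)^{S_n}$ with Haar probability. Let $\mathbb E_n$ be conditional expectation on the blocks $0,\dots,n$. We construct smooth maps $\Phi_n:G_n\to\mathbb E_nL_1(\Omega)$ such that, for all $y$:

1. $\frac12<\|\partial_s\Phi_n(y)\|_1<2$ for every $s\in S_n$;
2. $\mathbb E_n\Phi_{n+1}(y)=\Phi_n(B_ny)$ and $\|\Phi_{n+1}(y)-\Phi_n(B_ny)\|_1\le2^{-n}$;
3. for $n\ge1$, $D\Phi_n(y)$ has a left inverse $L_1(\Omega)\to Y_n$ of norm less than $5$.

Start with $\Phi_0(y)=\frac14\sin2\pi(y+\omega)$, where $\omega$ is the coordinate of block $0$. Its derivative has norm $1$.

Given $\Phi_n$, write $S=S_{n+1}$ and let $(\omega_s)_{s\in S}$ be the coordinates of block $n+1$. Choose a smooth $\kappa\ge0$ on $\mathbb R/\mathbb Z$ with integral $1$ and support of measure at most $1/(2|S|)$. Let $b$ be the mean-zero primitive of $\kappa-1$. Put $u_s(y)=(\partial_{R_ns}\Phi_n)(B_ny)$. For a large integer $N$ set
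$$\Phi_{n+1}(y)=\Phi_n(B_ny)+\frac1N\sum_{s\in S}u_s(y)\,b(Ny_s+\omega_s).$$
Condition 2 holds for large $N$. With $\kappa_s=\kappa(Ny_s+\omega_s)$, we have
$$\partial_s\Phi_{n+1}(y)=u_s(y)\kappa_s+O(1/N)$$
in $L_1$, uniformly in $y$. By independence $\|u_s\kappa_s\|_1=\|u_s\|_1$. Since $G_n$ is compact, condition 1 persists for large $N$.

For condition 3, fix $y$. The sets $D_s=\{\kappa_s>0,\ \kappa_t=0\text{ for all }t\ne s\}$ are disjoint. So the functionals $a_s(z)=\int_{D_s}\mathrm{sign}(u_s)\,z$ satisfy $\sum_s|a_s(z)|\le\|z\|_1$. We have $a_s(u_t\kappa_t)=0$ for $t\ne s$, and
$$a_s(u_s\kappa_s)=\|u_s\|_1\prod_{t\ne s}\Pr(\kappa_t=0)>\tfrac14.$$
The operator $A=(a_s/a_s(u_s\kappa_s))_{s\in S}$ therefore has norm at most $4$, and $A\,D\Phi_{n+1}(y)=I+O(1/N)$ uniformly in $y$. This gives condition 3 for large $N$.

**Conclusion.** By condition 2, $\Phi(y)=\lim\Phi_n(y_n)$ exists uniformly on $G$, and $\mathbb E_n\Phi(y)=\Phi_n(y_n)$. By condition 1, each $\Phi_n$ is $2$-Lipschitz for the $\ell_1$-norm.

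For $n\ge1$ let $J_n(y)=c_n(\cos2\pi y_s,\sin2\pi y_s)_{s\in S_n}\in\ell_1^{2|S_n|}$. Choose $c_n>0$ so that $J_n$ is bounded by $2^{-n}$ and is $2^{-n}$-Lipschitz. Put
$$Z=L_1(\Omega)\oplus_1\ell_1\simeq L_1,\qquad\Theta(y)=\big(\Phi(y),(J_n(y_n))_{n\ge1}\big).$$
Let $K=\Theta(G)$ and $\nu_\xi=\Theta_*\sigma_\xi$. By (5), hypothesis (a) holds with $C=6$.

The map $(\Phi_n,J_n)$ is injective on $G_n$. By condition 3 and Lemma 4.2, it has a locally $5$-Lipschitz left inverse $r_n$ defined near its image. Then
$$\psi_n\big(z,(w_k)_k\big)=Q_n\,r_n(\mathbb E_nz,w_n)$$
is defined near $K$ and satisfies (b) with $L=5$. Thus $\mathbb P\subset_c\mathcal F(L_1)$.

Conversely, $\mathcal F(L_1)\subset_c\mathbb P$ by (F1). Now (F2) proves Theorem B. ∎

## 5. Obstructions to complementation

Let $Y$ have a monotone basis with projections $\pi_k$. Let $\mathcal S$ be the convex set of all $1$-Lipschitz functions $\varphi\circ\pi_k$, with $k\ge1$ and $\varphi\in C^\infty(\pi_kY)$. We consider two choices of seminorms $p_m$ on $Y^*$:

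* **(I)** $p_m(a)=\|a\|$ for all $m$;
* **(II)** $Y=\ell_1$ and $p_m(a)=\max_{i\le m}|a_i|$.

The next proposition says that a single measure controls a weakly compact subset of $\mathcal F(Y)$. The products of cut-off functions in its proof come from Bourgain [Bo], whose method is also used in [KP, Ma].

**Proposition 5.1.** In either case, let $W\subset\mathcal F(Y)$ be relatively weakly compact and let $\varepsilon>0$. There are a compact $K\subset Y$, a probability $\rho$ on $K$, a number $\eta>0$ and an integer $m$ such that, for $g\in\mathcal S$,
$$\sup_K|g|\le\eta\quad\text{and}\quad\int p_m(\nabla g)\,d\rho\le\eta\qquad\Longrightarrow\qquad\sup_{\mu\in W}|\langle\mu,g\rangle|\le\varepsilon.$$

*Proof.* By (F6), we may assume $W\subset\mathcal F(K)$ with $K$ compact, convex and containing $0$. We may also assume that $W=-W$ lies in the unit ball and that $\varepsilon<1$. Suppose no $\rho,\eta,m$ work for this $K$.

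Fix $\eta$ and $m$. Let $\mathcal A$ be the set of $g\in\mathcal S$ with $\sup_K|g|\le\eta$ and $\langle\mu,g\rangle>\varepsilon$ for some $\mu\in W$. For every probability $\rho$ on $K$, some $g\in\mathcal A$ has $\int p_m(\nabla g)\,d\rho\le\eta$. By Hahn–Banach separation in $C(K)$, the convex hull of $\{p_m(\nabla g):g\in\mathcal A\}$ meets $\{h:\max h<2\eta\}$. In other words, there is a finitely valued random pair $(g,\mu)\in\mathcal S\times W$ with
$$\sup_K|g|\le\eta,\qquad\langle\mu,g\rangle>\varepsilon,\qquad\mathbb E\,p_m(\nabla g(y))<2\eta\quad\text{for all }y\in K.\tag{6}$$

We choose independent pairs $(g_k,\mu_k)$ satisfying (6), with parameters $\eta_k,m_k$ fixed inductively. Write
$$h_j=p_{m_j}(\nabla g_j),\qquad w_k=\prod_{j<k}(1-h_j).$$
These are random Lipschitz functions from $K$ to $[0,1]$. Let $L_k$ bound the Lipschitz constants of the finitely many values of $w_k$. Choose $\eta_k$ with $\eta_k(1+L_k)\le2^{-k}\varepsilon/8$. Choose $m_k>m_{k-1}$ so that all values of $g_1,\dots,g_{k-1}$ depend only on the first $m_k$ coordinates.

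For every outcome, every $y\in K$ and every $x\in Y$, we claim that
$$\sum_kw_k(y)\,|\langle\nabla g_k(y),x\rangle|\le2\|x\|.\tag{7}$$
In case (I) this follows from $\sum w_kh_k=\sum(w_k-w_{k+1})\le1$. In case (II) it suffices to take $x=e_i$. We have $\partial_ig_k=0$ if $i>m_{k+1}$, and $|\partial_ig_k|\le h_k$ if $i\le m_k$. At most one index $k$ remains, and it contributes at most $1$. This proves (7).

Integrating along segments in $K$, we see that every finite sum $\sum\pm w_kg_k$ has Lipschitz constant at most $2+\sum L_k\eta_k\le3$ on $K$. Thus $\mu\mapsto(\langle\mu,w_kg_k\rangle)_k$ is a bounded operator $\mathcal F(K)\to\ell_1$. By Schur's theorem, it maps $W$ to a relatively norm compact set. Hence $\langle\mu_k,w_kg_k\rangle\to0$ for every outcome. By bounded convergence,
$$\mathbb E\langle\mu_k,w_kg_k\rangle\to0.$$

On the other hand, $\bar w_k=\mathbb Ew_k$ is $L_k$-Lipschitz and satisfies $0\le1-\bar w_k\le2\sum_j\eta_j\le\varepsilon/4$. So $(1-\bar w_k)g_k$ has Lipschitz constant at most $\varepsilon/4+L_k\eta_k\le\varepsilon/2$ on $K$. Since $w_k$ is independent of $(g_k,\mu_k)$,
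$$\mathbb E\langle\mu_k,w_kg_k\rangle=\mathbb E\langle\mu_k,\bar w_kg_k\rangle\ge\varepsilon/2.$$
This is a contradiction. ∎

To apply this to arbitrary Lipschitz functions, put
$$M_kf(y)=\int_{\pi_kY}f(\pi_ky+w)\,\zeta_k(w)\,dw,$$
where $\zeta_k$ is a smooth probability density supported in the ball of radius $1/k$. If $f$ is $1$-Lipschitz, then $M_kf\in\mathcal S$ and $M_kf\to f$ uniformly on compact sets. So $\langle\mu,M_kf\rangle\to\langle\mu,f\rangle$ for every $\mu\in\mathcal F(Y)$. With the data of Proposition 5.1 we obtain:

> **(†)** If $f$ is $1$-Lipschitz, $\sup_K|f|<\eta$ and $\sup_W|\langle\mu,f\rangle|>\varepsilon$, then for some $k_0$ every $g\in\mathrm{conv}\{M_kf:k\ge k_0\}$ satisfies $\int p_m(\nabla g)\,d\rho>\eta$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

### 5.1. Proof of Theorem C(1)

Let $(\mu_n)\subset\mathcal F(\ell_1)$ and $(f_n)\subset B_{\mathrm{Lip}_0(\ell_1)}$ be weakly null. We must show that $\langle\mu_n,f_n\rangle\to0$. Fix $\varepsilon>0$ and apply case (II) to $W=\{\mu_n:n\ge1\}$.

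Let $Df$ be the weak limit along $\mathcal U$, in $L_2(\rho)^m$, of $(\partial_iM_kf)_{i\le m}$. Then $D:\mathrm{Lip}_0(\ell_1)\to L_\infty(\rho)^m$ is bounded and linear. A weakly null sequence in $L_\infty(\rho)$ is norm null in $L_1(\rho)$, so $\int p_m(Df_n)\,d\rho<\eta$ for large $n$. Also $f_n\to0$ pointwise, hence uniformly on $K$.

By Mazur's theorem, for every $k_0$ the function $Df_n$ is a norm limit of convex combinations of the functions $(\partial_iM_kf_n)_{i\le m}$, $k\ge k_0$. So (†) forces $|\langle\mu_n,f_n\rangle|\le\varepsilon$ for large $n$. ∎

### 5.2. Reflexive complemented subspaces

Let $X$ be reflexive, and let $u:X\to\mathcal F(Y)$ and $v:\mathcal F(Y)\to X$ satisfy $vu=I$ and $\|v\|=1$. After renorming we may assume that the basis of $Y$ is monotone. Apply case (I) with $W=u(B_X)$ and $\varepsilon=\frac12$.

Cover the compact set $\{v\delta_y:y\in K\}$ by finitely many balls of radius $\eta/2$. Let $X_0\subset X^*$ be the annihilator of their centres. For each unit vector $a\in X_0$, the function $f=v^*a$ satisfies the hypotheses of (†). The linear maps $D_ka=\nabla M_k(v^*a)$ satisfy $\|D_ka(y)\|\le\|a\|$ for all $y$.

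**The "only if" part of Theorem A(3).** Take $Y=c_0$. Then $X$ is separable, and it has the approximation property by (F1). By (†),
$$\eta\|a\|\le\lim_{\mathcal U}\|D_ka\|_{L_1(\rho;\ell_1)}\le\|a\|\qquad(a\in X_0).$$
So $X_0$ embeds in an ultrapower of an $L_1$-space, which is again an $L_1$-space. Being separable, $X_0$ embeds in $L_1[0,1]$. Since $X_0$ has finite codimension, so does $X^*$.

Finally, $\ell_3$ does not embed in $L_1$. So $\ell_{3/2}$ is complemented in $\mathbb P$ but not in $\mathbb H$. ∎

**Theorem C(2).** Let $Y$ be reflexive. Let $Da$ be the weak limit of $D_ka$ along $\mathcal U$ in the reflexive space $L_2(\rho;Y^*)$. By Mazur's theorem and (†), for $a\in X_0$ we have $\|Da(y)\|\le\|a\|$ a.e. and $\int\|Da\|\,d\rho\ge\eta\|a\|$. Hence
$$\eta\|a\|\le\|Da\|_{L_s(\rho;Y^*)}\le\|a\|\qquad(a\in X_0,\ 1\le s<\infty).\tag{8}$$
This is the required embedding. ∎

**Theorem C(3).** Take $Y=\ell_p$ and $X=\ell_q$, and write $Y^*=\ell_s$ and $X^*=\ell_r$. Choose the centres above to be finitely supported, so that $e_n\in X_0$ for all large $n$.

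For almost every $y$, the bound $\|\sum a_nDe_n(y)\|_s\le\|a\|_r$ holds for all finitely supported rational $a$ in that tail. For such $y$, the sequence $(De_n(y))$ is weakly null in $\ell_s$. If $z_n\to0$ weakly in $\ell_s$, then
$$\|z+z_n\|^s-\|z\|^s-\|z_n\|^s\to0\qquad\text{for each }z\in\ell_s.$$
By dominated convergence, for each $N$ we can successively choose $n_1<\dots<n_N$ such that, in $L_s(\rho;\ell_s)$,
$$\Big|\,\|D(e_{n_1}+\dots+e_{n_N})\|^s-\sum_{i\le N}\|De_{n_i}\|^s\Big|\le1.$$
By (8), $\eta^sN-1\le N^{s/r}$ and $\eta^sN^{s/r}\le N+1$ for all $N$. Thus $r=s$, that is, $q=p$. ∎

## 6. Proof of Theorem D

We verify the table in the introduction. Primes denote conjugate exponents.

* A space with the Dunford–Pettis property has no infinite-dimensional reflexive complemented subspace. So $\Sigma(\ell_1)=\emptyset$ by Theorem C(1).
* For $1<p<\infty$, Theorem C(3) and (F1) give $\Sigma(\ell_p)=\{p\}$.
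* For $1<p<\infty$, both $\ell_2$ and $\ell_p$ are complemented in $L_p$, so $2,p\in\Sigma(L_p)$ by (F1). If $q\in\Sigma(L_p)$, then Theorem C(2) with $s=p'$ embeds $\ell_{q'}$ in an $L_{p'}$-space. By type and cotype, $q$ lies between $2$ and $p$.
* The space $\ell_{q'}$ embeds in $L_1$ exactly when $q'\le2$. So $\Sigma(c_0)=\Sigma(\mathbb U)=[2,\infty)$ by Theorem A.
* Theorem B gives $\Sigma(L_1)=(1,\infty)$.

These sets are pairwise different, except for those of the isomorphic spaces $\ell_2$ and $L_2$. Conversely, isomorphic Banach spaces have isomorphic free spaces. ∎
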